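\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm,a4wide}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Optimal regularity for linearized Monge--Amp\`ere equations]{Failure of the gradient estimate and optimal H\"older exponents for linearized Monge--Amp\`ere equations in dimensions three and higher}
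\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that solutions of the homogeneous linearized Monge--Amp\`ere equation need not be Lipschitz in any dimension $n\geq3$ when the Hessian determinant of the potential is only pinched between two positive constants. We find the best H\"older exponent that is valid for all values of these constants. It is $1/4$ in dimension three, and $1/2$ if the equation is also uniformly elliptic. In dimensions $n\geq4$, the exponent in the Caffarelli--Guti\'errez theorem can be arbitrarily small, even for uniformly elliptic equations. As applications, we show that Savin's planar Liouville theorem, and the Lipschitz dependence of the gradient of a Monge--Amp\`ere potential on its density, fail in all dimensions $n\geq3$.
\end{abstract}
\maketitle

\section{Introduction}

In this paper, we study the optimal interior regularity of solutions $v$ to the linearized Monge--Amp\`ere equation
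\begin{equation}\label{LMA}
L_uv:=U^{ij}D_{ij}v=D_i(U^{ij}D_jv)=0
\end{equation}
when the convex potential $u$ is only known to satisfy
\begin{equation}\label{MAu}
0<\lambda\leq\det D^2u\leq\Lambda\quad\text{in }\Omega\subset\R^n.
\end{equation}
Here $U=(U^{ij})=\cof D^2u$, and we sum over repeated indices. The two forms of $L_u$ agree because the rows of $U$ are divergence free.

\medskip
The basic regularity result for \eqref{LMA} is the Harnack inequality of Caffarelli and Guti\'errez \cite{CG}. It gives an interior $C^\alpha$ estimate with a small exponent $\alpha(n,\lambda,\Lambda)>0$. Motivated by the semigeostrophic equations and by singular Abreu equations, Loeper \cite{Lo}, Le \cite{Le18} and Wang \cite{Wa}, among others, extended this estimate to right-hand sides in divergence form. Gu and Le \cite{GL} derived interior and global estimates of this type from critical Lorentz space bounds for the Green's function. Very recently, Cui, Gu, Le, Wang and Zhou \cite{CGLWZ} treated all bounded vector fields in all dimensions. We refer to \cite{Le24} for the general theory. In all of these results, the conclusion is H\"older continuity with an unspecified exponent.

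\medskip
It is natural to ask whether more is true, and in particular whether $Dv$ is bounded. Guti\'errez and Nguyen \cite{GN} proved $C^{1,\alpha}$ estimates when $\det D^2u$ is continuous; see also \cite{Cui}. Under \eqref{MAu} alone, Savin \cite{Sav} showed that globally Lipschitz solutions in $\R^2$ are affine, and he observed that this points to an interior $C^{1,\alpha}$ estimate in the plane. Wang and Zhou \cite{WZ} have now proved that estimate. To our knowledge, neither a gradient estimate nor a counterexample was available for $n\geq3$.

\medskip
For general uniformly elliptic equations, the H\"older exponent can be arbitrarily small. This happens in the plane for equations in divergence form (see \cite{PS}), and in $\R^3$ for equations in nondivergence form by a theorem of Safonov \cite{Saf}. These examples do not decide the question for \eqref{LMA}, which has both forms and whose coefficients come from a single convex function. In fact, they are homogeneous of some degree in $(0,1)$, and \eqref{LMA} does not admit such singularities; see Remark \ref{homrem}.

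\medskip
We will show that the gradient estimate nevertheless fails in every dimension $n\geq3$. We also prove that dimension three is exceptional: there is a H\"older exponent that does not deteriorate as $\Lambda/\lambda\to\infty$. The table below gives the largest $\beta\in[0,1]$ for which an interior $C^\beta$ estimate holds for all values of the structural constants. The constant in the estimate may depend on these values.
\[
\begin{array}{l|ccc}
 & n=2 & n=3 & n\geq4\\ \hline
\lambda\leq\det D^2u\leq\Lambda & 1 & 1/4 & 0\\
K^{-1}I\leq D^2u\leq KI & 1 & 1/2 & 0
\end{array}
\]
The first column follows from \cite{WZ}. The other two are proved here.

\medskip
Our examples start from polyhedral potentials whose vertices lie on the coordinate axes and accumulate at the origin. For them, \eqref{LMA} becomes a difference equation that can be solved explicitly. We then prove that its self-similar solutions persist when the potential is smoothed in a self-similar way. The estimates in dimension three come from a weak $L^2$ bound for the second order Taylor remainder of $v$, measured relative to that of $u$.

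\medskip
The following notions are used in the statements.

\begin{defn}[Sections and relative opening]
For $w\in C^1(\Omega)$, let $w_x(z):=w(z)-w(x)-Dw(x)\cdot(z-x)$. The \emph{section} of a convex function $u\in C^1(\Omega)$ with center $x$ and height $h$ is $S_u(x,h):=\{z\in\Omega:u_x(z)<h\}$. The \emph{opening of $v$ relative to $u$} at $x$ is
\[
\Theta(x):=\inf\{M\geq0:\ |v_x|\leq Mu_x\text{ in }\Omega\}.
\]
\end{defn}

\begin{defn}[Limit pairs]
Let $u,v\in C(\R^n)\cap C^\infty(\R^n\setminus\{0\})$. We call $(u,v)$ a \emph{limit pair} if there are constants $\lambda,\Lambda$ and functions $u_l,v_l\in C^\infty(\R^n)$ such that
\begin{enumerate}
\item[(a)] $u_l$ is convex, satisfies \eqref{MAu} in $\R^n$, and $L_{u_l}v_l=0$ in $\R^n$;
\item[(b)] $u_l=u$ outside $B_{r_l}$ where $r_l\to0$, and $v_l\to v$ uniformly in $\R^n$.
\end{enumerate}
The pair is \emph{uniformly elliptic} if $K^{-1}I\leq D^2u_l\leq KI$ with $K$ independent of $l$.
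\end{defn}

A singularity of $v$ in a limit pair therefore rules out the corresponding a priori estimate for smooth solutions.

\medskip
{\bf Notation.} We write $B_r(x)$ for open balls, $B_r=B_r(0)$, $|E|$ for Lebesgue measure, $\mathcal H^{n-1}$ for Hausdorff measure, and $E^\circ$ for the interior of $E$. The Legendre transform and the subdifferential of $w$ are $w^*$ and $\p w$. The value of a constant $C$ may vary between occurrences.

\medskip
The main results are stated in Section \ref{sec_res}. Section \ref{sec_pre} introduces polyhedral potentials and proves the key compactness result. We solve the difference equation in Section \ref{sec_disc} and construct the singular solutions in Section \ref{sec_ex}. The interior estimates are proved in Section \ref{sec_est}, and the applications in Section \ref{sec_app}.

\section{Statement of the main results}\label{sec_res}

\subsection{Singular solutions}
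Our first main result shows that solutions need not be Lipschitz, even if the potential is uniformly convex and $C^{1,1}$.

\begin{thm}\label{thm_iso}
Let $n=3$ and $\beta\in(1/2,1]$, or let $n\geq4$ and $\beta\in(0,1]$. Then there are $\alpha\in(0,\beta)$, $C>0$ and a uniformly elliptic limit pair $(u,v)$ in $\R^n$ such that
\begin{equation}\label{oscv}
C^{-1}r^\alpha\leq\osc_{B_r}v\leq Cr^\alpha\quad\text{for all }r>0.
\end{equation}
The function $v$ is a $W^{1,2}_{\rm loc}$ weak solution of \eqref{LMA} in all of $\R^n$, and it is not $C^\beta$ near the origin.
\end{thm}

Without uniform ellipticity, worse singularities occur in dimension three.

\begin{thm}\label{thm_aniso}
Let $n\geq3$, $\beta\in(1/4,1]$ and $p>2$. Then there is a limit pair $(u,v)$ in $\R^n$ such that $v\notin C^\beta(B_r)$ and $Dv\notin L^p(B_r)$ for every $r>0$.
\end{thm}

\subsection{Interior estimates with universal exponents}
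The thresholds $1/2$, $1/4$ and $2$ above are sharp. We state the matching estimates in the usual normalized setting, to which any compactly contained section can be reduced by an affine change of variables:
\begin{equation}\label{norm}
\Omega\text{ is convex},\quad B_1\subset\Omega\subset B_n,\quad u\in C(\overline\Omega)\cap C^2(\Omega)\text{ is convex},\quad u=0\text{ on }\p\Omega.
\end{equation}

\begin{thm}\label{thm_est}
Let $n\geq2$ and assume \eqref{MAu} and \eqref{norm}. Let $v\in C^2(\Omega)$ solve $L_uv=f$ in $\Omega$, where $\|v\|_{L^\infty(\Omega)}+\|f\|_{L^\infty(\Omega)}\leq1$. Let $\Omega'\Subset\Omega$ be open. Then the following hold with $C$ depending only on $n,\lambda,\Lambda$ and $\dist(\Omega',\p\Omega)$.
\begin{enumerate}
\item[(i)] $|\{x\in\Omega':\Theta(x)>M\}|\leq CM^{-2}$ for all $M>0$.
\item[(ii)] $\|Dv\|_{L^2(\Omega')}\leq C$.
\item[(iii)] If $n=3$, then $\|v\|_{C^{1/4}(\Omega')}\leq C$. More precisely, if $[Du]_{C^{0,\gamma}(\Omega')}\leq K$ for some $\gamma\in(0,1]$, and $\Omega''\Subset\Omega'$, then
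\begin{equation}\label{holder3}
\|v\|_{C^{(1+\gamma)/4}(\Omega'')}\leq C',
\end{equation}
where $C'$ depends in addition on $\gamma$, $K$ and $\dist(\Omega'',\p\Omega')$.
\end{enumerate}
\end{thm}

The case $\gamma=1$ of \eqref{holder3} is the $C^{1/2}$ estimate for uniformly elliptic equations.

\subsection{Applications}
The Liouville theorems in \cite{Sav,WZ} do not extend beyond the plane.

\begin{thm}\label{thm_Liou}
Let $n$ and $\beta$ be as in Theorem \ref{thm_iso}. Then there are $\alpha\in(0,\beta)$, a function $u\in C^\infty(\R^n)$ with $K^{-1}I\leq D^2u\leq KI$ for some $K$, and a nonconstant solution $v\in C^\infty(\R^n)$ of \eqref{LMA} such that
\[
|Dv(x)|\leq C(1+|x|)^{\alpha-1}\quad\text{in }\R^n.
\]
\end{thm}

By \cite[Theorem 1.8]{CGLWZ}, the solution of the Dirichlet problem for $\det D^2w=f$ on a ball, with fixed $C^3$ boundary data and $\lambda\leq f\leq\Lambda$, is a Lipschitz function of $f\in L^\infty$ with values in $C^\beta$, for some small $\beta>0$. This cannot be improved to Lipschitz dependence of $Dw$ in $L^\infty$, even for smooth perturbations of $f$.

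\begin{thm}\label{thm_stab}
Let $n=3$ and $\beta\in(1/4,1]$, or let $n\geq4$ and $\beta\in(0,1]$. Then there are $\lambda,\Lambda$ and $\varphi\in C^\infty(\p B_1)$ with the following property. For all $k\in\mathbb N$ and $M>0$, there are convex $w_0,w_1\in C^\infty(\overline{B_1})$ which satisfy \eqref{MAu} in $B_1$, equal $\varphi$ on $\p B_1$, and obey
\[
[w_1-w_0]_{C^{0,\beta}(B_{1/2})}>M\|\det D^2w_1-\det D^2w_0\|_{C^k(B_1)}.
\]
\end{thm}

\subsection{Comments}

\begin{rem} We make two observations on the results.
\begin{enumerate}
\item The ratio $\Lambda/\lambda$ in our examples comes from a compactness argument and is not explicit. By \cite{GN}, it cannot be close to $1$.
\item Estimates of the type in Theorem \ref{thm_est}(i), with a small exponent in place of $2$, go back to Lin \cite{Lin} for uniformly elliptic equations and to Guti\'errez and Tournier \cite{GTo} for $L_u$. For $n\geq3$, no exponent larger than $2$ is valid for all $\lambda,\Lambda$. Indeed, in the examples of Theorem \ref{thm_iso}, $|D^2v|\geq C^{-1}r^{\alpha-2}$ on a fixed fraction of each $B_r$. When $n=3$, this limits the exponent to $3/(2-\alpha)$, with $\alpha$ arbitrarily close to $1/2$. For $n>3$, one adds a quadratic polynomial in the remaining variables to $u$.
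\end{enumerate}
\end{rem}

\begin{rem} Several ingredients of the proofs have known origins.
\begin{enumerate}
\item The difference operator \eqref{discL} is the linearized discrete Monge--Amp\`ere operator of semi-discrete optimal transport; see \cite{GLSY,KMT}. Anisotropically self-similar potentials satisfying \eqref{MAu} appear in the examples of X.-J. Wang \cite{W95}.
\item The contact set inequality \eqref{contact} is the Aleksandrov--Bakelman--Pucci argument with $u$ in place of a paraboloid, as in \cite{CG,Sav}. We use that it holds with constant exactly one. This identifies the limit equation although $\Lambda/\lambda\to\infty$ along our sequences.
\item The spectral argument in Section \ref{sec_ex} follows the theory of collectively compact operators \cite{An}.
\end{enumerate}
\end{rem}

\section{Preliminaries and a key compactness result}\label{sec_pre}

\subsection{Sections and the Green's function}
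The following facts are standard; see \cite{C90,C91} and \cite[Chapter 5]{Le24}.

\begin{lem}\label{lem_sec}
Assume \eqref{MAu} and \eqref{norm}, and let $\Omega'\Subset\Omega$. There are $\gamma(n,\lambda,\Lambda)\in(0,1)$ and positive constants $C,t_1$, depending only on $n,\lambda,\Lambda$ and $\dist(\Omega',\p\Omega)$, such that:
\begin{enumerate}
\item[(a)] $|u|\leq C$ in $\Omega$, and $[Du]_{C^{0,\gamma}(\Omega')}\leq C$.
\item[(b)] For each $\delta>0$ there is $h>0$, depending only on $\delta$ and the same quantities, such that $S_u(x,h)\subset B_\delta(x)$ for all $x\in\Omega'$.
\item[(c)] If $x\in\Omega'$ and $0<t\leq t_1$, then $|S_u(x,t)|\geq C^{-1}t^{n/2}$, and $S_u(x,t)\subset S_u(z,Ct)$ for every $z\in S_u(x,t)$.
\end{enumerate}
\end{lem}

We also need the critical estimate of Gu and Le. What matters for us is that it does not depend on the height of the section.

\begin{lem}[{\cite[Lemma 4.1]{GL}}]\label{lem_G}
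Let $n\geq3$, let $u\in C^3(\Omega)$ be convex and satisfy \eqref{MAu}, and let $S_u(x_0,2h)\Subset\Omega$. Then the Green's function $g_S$ of $L_u$ in $S=S_u(x_0,h)$ satisfies
\[
\|g_S(\cdot,y)\|_{L^{\frac n{n-2},\infty}(S)}\leq C(n,\lambda,\Lambda)\quad\text{for all }y\in S.
\]
\end{lem}

\subsection{Self-similar potentials}
From here to the end of Section \ref{sec_ex}, we assume $n\geq3$ and allow solutions to be complex valued. We consider a number $\kappa$ and a matrix $A$ with
\begin{equation}\label{Akappa}
A=\diag(m_1,\dots,m_n),\qquad1<m_i<\kappa,\qquad\det A=\kappa^{n/2}.
\end{equation}

\begin{defn}
A convex function $u:\R^n\to\R$ is \emph{admissible} if $u(Ax)=\kappa u(x)$, and $u$ is smooth with $D^2u>0$ in $\R^n\setminus\{0\}$.
\end{defn}

For admissible $u$, we have
\begin{equation}\label{scal}
\det D^2u(Ax)=\det D^2u(x),\qquad L_u(v\circ A)=\kappa\,(L_uv)\circ A.
\end{equation}
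Thus $\det D^2u$ lies between two positive constants. If $A$ is a multiple of $I$, then $D^2u(Ax)=D^2u(x)$, so the same is true of the eigenvalues of $D^2u$. Since $u(0)=0$ and $Du(A^{-k}x)=\kappa^{-k}A^kDu(x)\to0$ as $k\to\infty$, we have $u>0$ away from the origin. By \eqref{Akappa}, $u$ grows superlinearly.

To remove the singularity of $u$, let $q(x)=\sqrt{1+|x|^2}$, and let $\varrho$ be smooth and convex on $\R$ with $\varrho(t)=|t|$ for $|t|\geq1/2$. Set
\begin{equation}\label{utilde}
\tilde u:=\tfrac12\big(u+q+\varrho(u-q)\big),\qquad\tilde u_l(x):=\kappa^{-l}\tilde u(A^lx).
\end{equation}
Then $\tilde u=q$ near $0$, $\tilde u=u$ outside a compact set, and $\tilde u$ is smooth with $D^2\tilde u>0$ in $\R^n$. Hence the functions $\tilde u_l$ satisfy \eqref{MAu} in $\R^n$ with fixed constants, and they equal $u$ outside balls shrinking to the origin. If $A$ is a multiple of $I$, then also $K^{-1}I\leq D^2\tilde u_l\leq KI$ for a fixed $K$.

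\begin{lem}\label{lem_Dir}
Let $u$ be admissible, let $\Omega\ni0$ be a bounded convex domain, and let $g\in C(\p\Omega)$. Then there is a unique bounded $v\in C^\infty(\Omega\setminus\{0\})\cap C(\overline\Omega\setminus\{0\})$ with $L_uv=0$ in $\Omega\setminus\{0\}$ and $v=g$ on $\p\Omega$. Moreover, $|v|\leq\max|g|$, and $v\geq0$ if $g\geq0$.
\end{lem}

\begin{proof}
Solve the Dirichlet problem for $L_{\tilde u_l}$ \cite[Theorem 6.13]{GT}. On each compact subset of $\overline\Omega\setminus\{0\}$, the coefficients are eventually independent of $l$. The maximum principle, interior estimates and boundary barriers therefore give a limit $v$ with the stated properties.

For uniqueness, let $v$ be a bounded real solution with $g=0$. Let $\chi$ be smooth, equal to $0$ near the origin and to $1$ outside a compact set, and let $\chi_l=\chi\circ A^l$. For $\e>0$ and $w=(v-\e)_+$, testing the equation with $\chi_l^2w$ gives
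\[
\int\chi_l^2\,UDw\cdot Dw\,dx\leq4\|v\|^2_{L^\infty}\int UD\chi_l\cdot D\chi_l\,dx=C\kappa^{-l(n-2)/2}.
\]
Letting $l\to\infty$, we find $w=0$. Thus $v\leq0$, and similarly $v\geq0$.
\end{proof}

\subsection{Polyhedral potentials}

\begin{defn}
An \emph{axial configuration} for $(A,\kappa)$ consists of a set $X$ and an even function $H:X\to(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] $X$ is a locally finite subset of $\R^n\setminus\{0\}$. It lies in the union of the coordinate axes and meets each of them.
\item[(b)] $X=-X=AX$ and $H(Az)=\kappa H(z)$.
\item[(c)] For consecutive points $z,z'\in X$ on a semi-axis, the number
\[
t(z,z'):=\frac{|z|H(z')-|z'|H(z)}{|z'|-|z|}
\]
is positive, and it increases strictly as the pair moves outward.
\end{enumerate}
\end{defn}

Fix such a configuration. For $z\in X$, let $z^-$ and $z^+$ be the preceding and the following point on its semi-axis, and let $I_z:=[t(z^-,z),t(z,z^+)]$. We have $I_{Az}=\kappa I_z$, so the intervals belonging to one semi-axis tile $(0,\infty)$. Define
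\[
p_i(t):=\min_{z\in X\cap\R e_i}\frac{t+H(z)}{|z|}\qquad(t>0).
\]
By (c), the minimum is attained at $z$ exactly when $t\in I_z$. The function $p_i$ is increasing, and $p_i(\kappa t)=(\kappa/m_i)p_i(t)$. Let
\[
\phi(y):=\sup_{z\in X}\big(z\cdot y-H(z)\big)=\max_ip_i^{-1}(|y_i|),\qquad u_0:=\phi^*.
\]
The sublevel set $\{\phi\leq t\}$ is the box $\prod_i[-p_i(t),p_i(t)]$. The function $\phi$ is superlinear at infinity and is $o(|y|)$ at the origin. Hence $u_0$ is finite, and positive away from $0$. It satisfies $u_0(Ax)=\kappa u_0(x)$ and $u_0=H$ on $X$.

The \emph{cell} of $z\in X$ is $C_z:=\{y:\phi(y)=z\cdot y-H(z)\}$. For $z=|z|e_i$,
\begin{equation}\label{cell}
C_z=\{y:\ y_i=p_i(t)\text{ and }|y_l|\leq p_l(t)\text{ for all }l\neq i,\text{ for some }t\in I_z\}.
\end{equation}
The cells are compact convex polytopes with nonempty interior, and they form a locally finite tiling of $\R^n\setminus\{0\}$. For $y\neq0$, the set $\p\phi(y)$ is the convex hull of $\{z:y\in C_z\}$, and it does not contain $0$. The Monge--Amp\`ere measure of $u_0$ is
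\[
\nu_0=\sum_{z\in X}|C_z|\,\delta_z.
\]

For a function $F$ on $X$, define
\begin{equation}\label{discL}
\cL F(z):=\sum_{z'\neq z}c(z,z')\big(F(z')-F(z)\big),\qquad c(z,z'):=\frac{\mathcal H^{n-1}(C_z\cap C_{z'})}{|z-z'|}.
\end{equation}
We call $z,z'$ \emph{neighbors} if $c(z,z')>0$. The cell $C_z$ is cut out by the inequalities $(z'-z)\cdot y\leq H(z')-H(z)$, and each facet comes from exactly one neighbor $z'$. If $H$ is replaced by $H+sF$ with $F$ real and bounded, this facet moves outward by $s(F(z')-F(z))/|z'-z|$. The new cell therefore has volume
\begin{equation}\label{volvar}
|C_z|+s\,\cL F(z)+O(s^2)\quad\text{as }s\to0.
\end{equation}
Also, $\cL$ annihilates linear functions, because the outer normal integrates to zero over $\p C_z$.

We can read off the coefficients from \eqref{cell}. For $z=re_i$ and $z'=r'e_j$ in $X$ with $r,r'>0$, let
\begin{equation}\label{cbar}
\bar c(z,z'):=\begin{cases}
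\displaystyle\frac1{rr'}\int_{I_z\cap I_{z'}}\prod_{l\neq i,j}p_l(t)\,dt&\text{if }i\neq j,\\[3mm]
\displaystyle\frac1{|r-r'|}\prod_{l\neq i}p_l\big(t(z,z')\big)&\text{if }i=j\text{ and }z,z'\text{ are consecutive},
\end{cases}
\end{equation}
and let $\bar c(z,z')=0$ otherwise. In the first case $c(z,\pm z')=2^{n-2}\bar c(z,z')$, and in the second case $c(z,z')=2^{n-1}\bar c(z,z')$. The point $z$ has no other neighbors. Consequently,
\begin{equation}\label{evenL}
\cL F(z)=2^{n-1}\sum_{z'}\bar c(z,z')\big(F(z')-F(z)\big)\quad\text{if $F$ is even},
\end{equation}
where $z,z'$ lie on the positive semi-axes. Moreover, \eqref{Akappa} and \eqref{cbar} give
\begin{equation}\label{cscal}
c(Az,Az')=\kappa^{(n-2)/2}c(z,z').
\end{equation}

Fix $t_0>0$ that is not an endpoint of any $I_z$. The set $X_0:=\{z\in X:t_0\in I_z\}$ has one point on each semi-axis. Its convex hull $P$ is a cross-polytope, and the facets of $P$ are simplices. If $z\in X\cap P^\circ$, then $I_z\subset(0,t_0)$, so all neighbors of $z$ lie in $P$. Let
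\[
\cV:=\{F:X\cap P\to\mathbb C\ :\ F\text{ is bounded and }\cL F=0\text{ in }X\cap P^\circ\}.
\]
For $F\in\cV$, let $\widehat F$ be the function on $\bigcup_{k\geq0}A^{-k}\p P$ that is affine on each facet and equals $F$ at the vertices.

\begin{lem}\label{lem_uniq}
An element of $\cV$ is determined by its values on $X_0$. In particular, $\dim\cV\leq2n$.
\end{lem}

\begin{proof}
Let $F\in\cV$ be real and vanish on $X_0$. Sum $F\,\cL F$ over the finite set $(X\cap P^\circ)\setminus A^{-k}P$. This bounds
\[
\sum_{z,z'\in(X\cap P)\setminus A^{-k}P}c(z,z')\big(F(z)-F(z')\big)^2
\]
by $C\|F\|_\infty^2$ times the sum of $c(z,z')$ over $z\notin A^{-k}P$ and $z'\in A^{-k}P$. The last sum has finitely many terms and equals $C\kappa^{-k(n-2)/2}$ by \eqref{cscal}. Letting $k\to\infty$, we see that $F$ is constant on each semi-axis, so $F=0$.
\end{proof}

\begin{lem}\label{lem_smooth}
There are admissible functions $u_j$ converging to $u_0$ locally uniformly in $\R^n$.
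\end{lem}

\begin{proof}
We use a regularized maximum, as in \cite[Chapter I, Section 5]{De}. The function $w(x):=\max\{x\cdot y-\phi(y):1\leq\phi(y)\leq\kappa\}$ is convex and Lipschitz, and $w(0)=-1$. Since $\phi(\kappa A^{-1}y)=\kappa\phi(y)$, we have
\[
u_0(x)=\sup_{k\in\Z}\kappa^{-k}w(A^kx).
\]
Let $w_j$ be the sum of $j^{-1}\sqrt{1+|x|^2}$ and a mollification of $w$ at scale $1/j$. Let $\xi_k$, $k\in\Z$, be independent random variables with a common smooth density supported in $[-1,1]$, and set
\[
u_j(x):=\mathbb E\Big[\sup_{k\in\Z}\kappa^{-k}\big(w_j(A^kx)+\xi_k/j\big)\Big].
\]
This function is convex, and a shift of $k$ shows that $u_j(Ax)=\kappa u_j(x)$.

Fix a compact set $E\subset\R^n\setminus\{0\}$ such that the sets $A^kE^\circ$ cover $\R^n\setminus\{0\}$. There is $k_0$ such that, for all $x\in E$ and all large $j$, the terms with $k\leq-k_0$ are negative and those with $k\geq k_0$ are at most $C\kappa^{-k}(1+|A^kx|)\leq\frac12\min_Eu_0$. The maximum of the remaining terms tends to $u_0$, uniformly in $x\in E$ and in the $\xi_k$. Hence, for large $j$,
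\[
u_j(x)=M_j\big((\kappa^{-k}w_j(A^kx))_{|k|<k_0}\big)\quad\text{on }E,
\]
where $M_j$ is a mollification of the maximum function. It is smooth and convex, and its partial derivatives are nonnegative with sum $1$. As $D^2w_j>0$, the function $u_j$ is smooth with $D^2u_j>0$ in $E^\circ$. The lemma follows by scaling.
\end{proof}

\subsection{The key compactness result}
The next proposition shows that $\cL$ is the limit of the operators $L_{u_j}$.

\begin{prop}\label{keyprop}
Let $u_j$ be as in Lemma \ref{lem_smooth} and let $\Omega\supset P$ be open. Let $v_j$ be uniformly bounded solutions of $L_{u_j}v_j=0$ in $\Omega\setminus\{0\}$. Then there are $F\in\cV$ and a subsequence along which $v_j\to F$ at every point of $X\cap P$, and $v_j\to\widehat F$ uniformly on $A^{-k}\p P$ for every $k\geq0$.
\end{prop}

\begin{proof}
We may assume that $v_j$ is real and $|v_j|\leq1$. Fix $k_0\in\mathbb N$ and let $X':=(X\cap P)\setminus A^{-k_0}P^\circ$. By a diagonal argument, it suffices to prove the convergence on $X'$ and on $A^{-k}\p P$ for $k\leq k_0$, and the equation $\cL F(z)=0$ at those $z\in X'\cap P^\circ$ whose neighbors all belong to $X'$.

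The set $\{y:\p\phi(y)\subset\Omega\setminus\{0\}\}$ is open. It contains $\{0<\phi\leq t_0\}$ and the sets $C_z^\circ$ for $z\in X'$. We can thus choose an open set $Y$, compactly contained in it, such that
\begin{itemize}
\item $C_z\subset Y$ for $z\in X'\cap P^\circ$, and $|C_z\cap Y|>\frac12|C_z|$ for all $z\in X'$;
\item $Y$ contains the corners of the boxes $\{\phi\leq\kappa^{-k}t_0\}$ for $0\leq k\leq k_0$.
\end{itemize}
Let $E\subset\Omega\setminus\{0\}$ be a compact neighborhood of $\p\phi(\overline Y)$. Along a subsequence, the graphs of $v_j|_E$ converge in the Hausdorff distance to a compact set $G\subset E\times[-1,1]$. For $x\in E$, let $\underline v(x)$ and $\overline v(x)$ be the least and the greatest $a$ with $(x,a)\in G$. Write $F^s=\underline v$ if $s>0$, and $F^s=\overline v$ if $s<0$.

\medskip\noindent
{\bf Step 1:} Perturbed Legendre transforms. For $s\neq0$, let
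\[
\Phi_j^s(y):=\max_{x\in E}\big(x\cdot y-u_j(x)-sv_j(x)\big),\qquad
\Phi^s(y):=\max_{(x,a)\in G}\big(x\cdot y-u_0(x)-sa\big).
\]
These functions are convex, and $\Phi_j^s\to\Phi^s$ locally uniformly. For $y\in\overline Y$, the function $x\cdot y-u_0(x)$ is maximal only on $\p\phi(y)\subset E^\circ$. So, for small $|s|$ and large $j$, every maximum point $x$ in the definition of $\Phi^s_j(y)$, $y\in Y$, lies in $E^\circ$. At such a point,
\[
y=Du_j+sDv_j,\qquad D^2u_j+sD^2v_j\geq0,\qquad\tr\big((D^2u_j)^{-1}(D^2u_j+sD^2v_j)\big)=n.
\]
The arithmetic-geometric mean inequality gives $\det(D^2u_j+sD^2v_j)\leq\det D^2u_j$ there. Let $\nu_j$ be the Monge--Amp\`ere measure of $u_j$. Since $D\Phi_j^s(y)$ is the maximum point whenever it exists, the area formula yields
\begin{equation}\label{contact}
|\{y\in Y:D\Phi^s_j(y)\in O\}|\leq\nu_j(O\cap E)\quad\text{for all Borel sets }O.
\end{equation}

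For almost every $y\in Y$, the points $x_j:=D\Phi_j^s(y)$ converge to $x:=D\Phi^s(y)$. From $sv_j(x_j)=x_j\cdot y-u_j(x_j)-\Phi^s_j(y)$, we then obtain
\begin{equation}\label{vconv}
v_j(x_j)\to F^s(x).
\end{equation}
The measures $\nu_j$ converge weakly to $\nu_0$. By \eqref{contact} and Fatou's lemma,
\[
|\{y\in Y:D\Phi^s(y)\in O\}|\leq\nu_0(\overline O\cap E)\quad\text{for all open sets }O.
\]
Hence $D\Phi^s(y)$ belongs to the finite set $X\cap E$ for almost every $y\in Y$. By continuity,
\begin{equation}\label{Phis}
\Phi^s(y)=\max_{z\in X\cap E}\big(z\cdot y-H(z)-sF^s(z)\big)\quad\text{for all }y\in Y.
\end{equation}
Let $C_z^s$ be the set of $y\in Y$ at which $z$ attains this maximum. Then
\begin{equation}\label{Czs}
|C_z^s|\leq|C_z|,\qquad\lim_{s\to0}|C_z^s|=|C_z\cap Y|.
\end{equation}

\medskip\noindent
{\bf Step 2:} Convergence on $X'$. Suppose that $\underline v(z)<a<\overline v(z)$ for some $z\in X'$. Let $B\subset E$ be a closed ball centered at $z$ that contains no other point of $X$. For small $s>0$, \eqref{contact}, \eqref{vconv} and Fatou's lemma give
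\[
|C_z^s|\leq\liminf_j\nu_j(B\cap\{v_j<a\}),\qquad|C_z^{-s}|\leq\liminf_j\nu_j(B\cap\{v_j>a\}).
\]
Thus $|C_z^s|+|C_z^{-s}|\leq\nu_0(B)=|C_z|$. Letting $s\to0$, we get $2|C_z\cap Y|\leq|C_z|$, contrary to the choice of $Y$. Therefore $v_j\to F:=\underline v=\overline v$ on $X'$.

\medskip\noindent
{\bf Step 3:} The limit equation. Let $z\in X'\cap P^\circ$ have all its neighbors in $X'$. Since $C_z\subset Y$, \eqref{volvar} and \eqref{Czs} give $s\,\cL F(z)+O(s^2)\leq0$ for small $s$ of either sign. Hence $\cL F(z)=0$.

\medskip\noindent
{\bf Step 4:} Convergence on the facets. Let $\Delta$ be a facet of $A^{-k}P$, $k\leq k_0$, with vertices $z_1,\dots,z_n\in X'$. One of the corners $y$ of $\{\phi\leq\kappa^{-k}t_0\}$ belongs to $C_{z_1},\dots,C_{z_n}$ and to no other cell, so $\Delta=\p\phi(y)$. Choose $\xi\in\R^n$ with $\xi\cdot z_i=F(z_i)$ for all $i$. By \eqref{Phis}, $\Phi^s(y+s\xi)=\phi(y)$ for small $|s|$.

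Let $(x,a)\in G$ with $x\in\Delta$. Then $x\cdot y-u_0(x)=\phi(y)$, so the definition of $\Phi^s$ gives $s(\xi\cdot x-a)\leq0$ for both signs of $s$. Thus $a=\xi\cdot x=\widehat F(x)$. This means that $v_j\to\widehat F$ uniformly on $\Delta$.
\end{proof}

\section{Self-similar solutions of the difference equation}\label{sec_disc}

We call $\mu_0\in\mathbb C$ a \emph{multiplier} of an axial configuration if $|\mu_0|>1$ and there is a nonzero function $F$ on $X$ with
\[
\cL F=0\quad\text{and}\quad F(Az)=\mu_0F(z)\quad\text{on }X.
\]
In this section, we find configurations with small multipliers. They depend on a large parameter $N$, and $a\sim b$ means $a/b\to1$ as $N\to\infty$. The indices of $e_i$ and $p_i$ are read modulo $n$.

\begin{lem}\label{lem_4}
Let $n\geq4$. For large $N$, there is an axial configuration with $A=N^nI$ that has a multiplier bounded independently of $N$.
\end{lem}

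\begin{proof}
Take $\kappa=N^{2n}$ and
\[
X=\{\pm z_k:k\in\Z\},\qquad z_k=N^ke_k,\qquad H(z)=|z|^2.
\]
Then $t(z,z')=|z||z'|$ and $I_{z_k}=[N^{2k-n},N^{2k+n}]$. Hence $\bar c(z_k,z_{k'})=0$ if $|k-k'|>n$. The shift $k\mapsto k+1$ acts on the points and on the cells by a rotation and a dilation by $N$. Therefore $\bar c(z_k,z_{k+j})=N^{k(n-2)}c_j$, where $c_j:=\bar c(z_0,z_j)$. By \eqref{evenL}, the function $F(\pm z_k)=\omega^k$ satisfies $\cL F=0$ if
\begin{equation}\label{char4}
\sum_{j=1}^nc_j\big[(\omega^j-1)+N^{-j(n-2)}(\omega^{-j}-1)\big]=0.
\end{equation}

For $1\leq l\leq n-1$ and $N^{n-2}\leq t\leq N^n$, we have $p_l(t)=N^{-l}t+N^l$. So, for $0<\tau\leq1$,
\[
\frac{p_l(N^n\tau)}{N^{\max\{l,n-l\}}}\to\pi_l(\tau):=\begin{cases}\tau&\text{if }l<n/2,\\1+\tau&\text{if }l=n/2,\\1&\text{if }l>n/2,\end{cases}
\]
and the left-hand side is at most $2$. Let $\Pi=\prod_{l=1}^{n-1}N^{\max\{l,n-l\}}$. From \eqref{cbar}, we obtain $c_n/\Pi\to0$ and
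\[
\frac{c_j}\Pi=N^{n-j-\max\{j,n-j\}}\Big(\int_0^1\prod_{1\leq l<n,\ l\neq j}\pi_l\,d\tau+o(1)\Big)\quad\text{for }1\leq j<n.
\]
Thus $c_j/\Pi$ has a positive limit $d_j$ if $j\leq n/2$, and tends to $0$ otherwise. After division by $\Pi$, the left-hand side of \eqref{char4} converges locally uniformly in $\mathbb C\setminus\{0\}$ to
\[
Q(\omega)=\sum_{1\leq j\leq n/2}d_j(\omega^j-1).
\]
The root $\omega=1$ of $Q$ is simple, and $\re Q<0$ at every other point of the closed unit disc. Since $\deg Q\geq2$, there is a root $\omega_\infty$ with $|\omega_\infty|>1$. (For $n=4$, $Q=\frac12(\omega-1)(\omega+4)$.) By Hurwitz's theorem, \eqref{char4} has roots $\omega_N\to\omega_\infty$, and $\mu_0=\omega_N^n$ is the desired multiplier.
\end{proof}

In dimension three, we need two families of points.

\begin{lem}\label{lem_3}
Let $n=3$. For large $N$, there is an axial configuration with $A=N^6I$ that has a multiplier $\mu_0\sim(-4N)^3$.
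\end{lem}

\begin{proof}
Take $\kappa=N^{12}$ and $X=\{\pm a_k,\pm b_k:k\in\Z\}$, where
\[
a_k=N^{2k}e_k,\qquad b_k=N^{2k-1}e_{k-1},\qquad H(a_k)=H(b_k)=N^{4k}.
\]
The points $a_k,b_{k+1},a_{k+3}$ are consecutive on a semi-axis. We compute
\[
T:=t(a_0,b_1)=N^3+N^2+N,\qquad T':=t(b_0,a_2)=N^3\frac{1-N^{-3}}{1-N^{-5}},
\]
so $0<T-T'=O(N^2)$. This is an axial configuration with
\[
I_{a_k}=[N^{4k-8}T',N^{4k}T],\qquad I_{b_k}=[N^{4k-4}T,N^{4k}T'].
\]
The shift $k\mapsto k+1$ acts on the points and on the cells by a rotation and a dilation by $N^2$, so it multiplies $\bar c$ by $N^2$.

On $I_{b_0}\subset I_{a_0}\cap I_{a_1}$, we have
\[
p_0(t)=t+1,\qquad p_1(t)=N^2+N^{-2}t,\qquad p_2(t)=N(t+1).
\]
On $[T',T]$, the first two formulas still hold, and $p_2(t)=N^4+N^{-4}t$. Comparing the intervals, we find that, up to shifts, exactly six pairs have $\bar c\neq0$. By \eqref{cbar} and the monotonicity of the $p_i$, their coefficients satisfy
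\begin{gather*}
\bar c(a_0,b_0)\sim N^6,\qquad\bar c(a_0,a_1)\sim\tfrac12N^5,\qquad\bar c(b_0,a_1)\sim\tfrac12N^5,\\
\bar c(a_0,b_1)\sim N^5,\qquad\bar c(a_0,a_2)=O(1),\qquad\bar c(b_0,a_2)=O(N).
\end{gather*}
In particular, the coefficients joining $a_0$ or $b_0$ to points of negative index are $O(N^3)$.

We look for a solution of the form $F(\pm a_k)=\xi(N\zeta)^k$, $F(\pm b_k)=\eta(N\zeta)^k$, with $\zeta\neq0$. It suffices to impose $\cL F(a_0)=\cL F(b_0)=0$. By \eqref{evenL}, these equations, divided by $4N^6$, read
\[
\left[\begin{pmatrix}\zeta/2-1&1+\zeta\\1+\zeta/2&-1\end{pmatrix}+o(1)\right]\begin{pmatrix}\xi\\\eta\end{pmatrix}=0.
\]
The error term is holomorphic in $\zeta$ and tends to $0$ locally uniformly in $\mathbb C\setminus\{0\}$. The limit matrix has determinant $-\zeta(\zeta+4)/2$. By Hurwitz's theorem, there is a nonzero solution for some $\zeta_N\to-4$. Then $\mu_0=(N\zeta_N)^3$ is a multiplier.
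\end{proof}

The last configuration is anisotropic.

\begin{lem}\label{lem_an}
Let $n\geq3$, $N\geq4$, $\kappa=N^4$ and $A=\diag(2N,2N,N^4/4,N^2,\dots,N^2)$. Then there is an axial configuration with a multiplier $\mu_0\in(2N,4N)$.
\end{lem}

\begin{proof}
Condition \eqref{Akappa} holds. Take $X=\{\pm m_i^ke_i:k\in\Z,\ 1\leq i\leq n\}$ and $H(\pm m_i^ke_i)=\kappa^k$. This is an axial configuration, since $t(m_i^ke_i,m_i^{k+1}e_i)=\kappa^k(\kappa-m_i)/(m_i-1)$. Write $m=2N$, and let
\[
F(\pm m^ke_1)=\mu^k,\qquad F(\pm m^ke_2)=-\mu^k,\qquad F=0\text{ on the other axes}.
\]
By symmetry and scaling, $\cL F=0$ as soon as $\cL F(e_1)=0$.

The only neighbors of $e_1$ on the second axis are $\pm e_2$. Let $a=2c(e_1,e_2)>0$, and let $b$ be the sum of $c(e_1,z)$ over the points $z$ outside the first two axes. Set
\[
J(\mu):=c(e_1,me_1)(\mu-1)+c(e_1,m^{-1}e_1)(\mu^{-1}-1).
\]
Then $\cL F(e_1)=J(\mu)-2a-b$. Since $\cL x_1=0$, we have $J(m)=a+b<2a+b$. As $J$ is convex and $J(1)=0$, we also have $J(2m-1)\geq2J(m)\geq2a+b$. So $J(\mu_0)=2a+b$ for some $\mu_0\in(m,2m-1]$.
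\end{proof}

\section{Singular solutions of linearized Monge--Amp\`ere equations}\label{sec_ex}

In this section, we prove Theorems \ref{thm_iso} and \ref{thm_aniso}. We first show that multipliers persist when the potential is smoothed.

\begin{prop}\label{prop_pers}
Let $\mu_0$ be a multiplier of an axial configuration, and let $\e>0$. Then there are an admissible $u$, a number $\mu\in\mathbb C$ with $|\mu|>1$ and $|\mu-\mu_0|<\e$, and a nonzero $V\in C(\R^n)\cap C^\infty(\R^n\setminus\{0\})$ such that
\begin{equation}\label{Floq}
L_uV=0\quad\text{in }\R^n\setminus\{0\},\qquad V(Ax)=\mu V(x).
\end{equation}
If $\mu_0\notin\{m_1,\dots,m_n\}$, we can also arrange that $D_3V\not\equiv0$.
\end{prop}

\begin{proof}
Let $u_j$ be given by Lemma \ref{lem_smooth}. For $g\in C(\p P)$, let $v$ be the solution of $L_{u_j}v=0$ in $P^\circ\setminus\{0\}$ with boundary data $g$ from Lemma \ref{lem_Dir}, and define
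\[
T_jg:=(v\circ A^{-1})|_{\p P}.
\]
Since $A^{-1}\p P$ is a compact subset of $P^\circ\setminus\{0\}$, interior estimates show that $T_j$ is a compact operator on $C(\p P)$. We write $\|\cdot\|$ for the supremum norm on $\p P$.

Let $\Sigma$ be the set of eigenvalues of the map $F\mapsto F\circ A^{-1}$ on $\cV$. It is finite by Lemma \ref{lem_uniq}. It contains $\theta_0:=1/\mu_0$, because the solution associated with $\mu_0$ is bounded on $X\cap P$. Denote its restriction to $X\cap P$ by $F_0$.

\medskip\noindent
{\bf Step 1:} Limits of approximate eigenfunctions. Suppose that, along a subsequence,
\[
\|g_j\|=1,\qquad\theta_j\to\theta\neq0,\qquad\|T_jg_j-\theta_jg_j\|\to0.
\]
We claim that a further subsequence of $g_j$ converges to $\widehat F$, where $F\in\cV$ is nonzero and $F\circ A^{-1}=\theta F$. In particular, $\theta\in\Sigma$.

Let $v_j$ be the solution with data $g_j$. By \eqref{scal}, $v_j\circ A^{-1}$ is a solution in $AP^\circ\setminus\{0\}$, and $AP^\circ\supset P$. Proposition \ref{keyprop} applies to it; call the limit $\theta F$. By Lemma \ref{lem_Dir}, $v_j\circ A^{-1}-\theta_jv_j\to0$ uniformly in $P\setminus\{0\}$. Hence $v_j\to F$ on $X\cap P$ and $g_j\to\widehat F$ on $\p P$. It follows that $\|\widehat F\|=1$ and $F\circ A^{-1}=\theta F$.

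\medskip\noindent
{\bf Step 2:} Existence of approximate eigenfunctions. We claim that there are $g_j\to\widehat F_0$ with $\|T_jg_j-\theta_0g_j\|\to0$.

Let $\eta=1/(4n)$ and $\Omega=(1+\eta)P^\circ$. For $z\in X_0$, let $\ell_z(x)=x\cdot z/|z|^2$, and let $w_{j,z}$ be the bounded solution of $L_{u_j}w=0$ in $\Omega\setminus\{0\}$ with boundary data $(\ell_z)_+$. If $z'\in X_0\setminus\{z\}$, then $(\ell_z)_++\ell_{z'}\leq1+\eta$ in $\overline\Omega$. Affine functions are solutions, so
\[
(\ell_z)_+\leq w_{j,z}\leq1+\eta-\ell_{z'}.
\]
Thus $w_{j,z}(z)\geq1$ and $0\leq w_{j,z}(z')\leq\eta$. The matrix $(w_{j,z}(z'))_{z,z'\in X_0}$ is therefore diagonally dominant, with inverse bounded uniformly in $j$. Linear combinations of the $w_{j,z}$ now give uniformly bounded solutions $v_j$ in $\Omega\setminus\{0\}$ with $v_j=F_0$ on $X_0$. By Proposition \ref{keyprop} and Lemma \ref{lem_uniq}, $v_j\to\widehat F_0$ uniformly on $\p P\cup A^{-1}\p P$. The claim holds with $g_j=v_j|_{\p P}$.

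\medskip\noindent
{\bf Step 3:} Exact eigenfunctions. Let $\mathbb D$ be a small closed disc centered at $\theta_0$, with $0\notin\mathbb D$ and $\p\mathbb D\cap\Sigma=\emptyset$. By Step 1, there is $\delta>0$ such that
\[
\|T_jg-\theta g\|\geq\delta\|g\|\quad\text{for all }g\in C(\p P),\ \theta\in\p\mathbb D\text{ and large }j.
\]
Suppose that $T_j$ has no eigenvalue in $\mathbb D$. As $T_j$ is compact, its resolvent is then holomorphic near $\mathbb D$. By the maximum modulus principle, $(T_j-\theta_0)^{-1}$ has norm at most $1/\delta$. This contradicts Step 2 when $j$ is large.

Hence there are $\theta_j\to\theta_0$ and $g_j$ with $\|g_j\|=1$ and $T_jg_j=\theta_jg_j$. By uniqueness in Lemma \ref{lem_Dir}, the solution $V_j$ with data $g_j$ satisfies $V_j(A^{-1}x)=\theta_jV_j(x)$ in $P\setminus\{0\}$. This relation extends $V_j$ to a smooth solution in $\R^n\setminus\{0\}$. Since $|\theta_j|<1$, it extends continuously by $V_j(0)=0$. For large $j$, we obtain \eqref{Floq} with $u=u_j$, $V=V_j$ and $\mu=1/\theta_j$.

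\medskip\noindent
{\bf Step 4:} The last assertion. Suppose that $V_j$ is independent of $x_3$ for infinitely many $j$. By Step 1, we may assume $g_j\to\widehat F\neq0$ along these indices. Let $\pm z_3$ be the points of $X_0$ on the third axis. Then $V_j(\pm z_3)=V_j(0)=0$, so $F(\pm z_3)=0$.

Let $z\in X_0$ lie on the $i$th axis, $i\neq3$. The point $x=m_i^{-1}z+(1-m_i^{-1})z_3$ lies on an edge of $P$, and $V_j(x)=V_j(A^{-1}z)=\theta_jV_j(z)$. In the limit, $m_i^{-1}F(z)=\mu_0^{-1}F(z)$. If $\mu_0\notin\{m_1,\dots,m_n\}$, then $F=0$ on $X_0$, a contradiction.
\end{proof}

Next, we approximate $V$ by entire smooth solutions.

\begin{lem}\label{lem_pair}
Let $u,\mu,V$ be as in Proposition \ref{prop_pers}, and let $\tilde u$ be given by \eqref{utilde}. Then there is $\tilde V\in C^\infty(\R^n)$ such that $L_{\tilde u}\tilde V=0$ and $\tilde V-V$ is bounded in $\R^n$. Consequently, $(u,\re(aV))$ is a limit pair for every $a\in\mathbb C$. It is uniformly elliptic if $A$ is a multiple of $I$.
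\end{lem}

\begin{proof}
Let $\chi$ be smooth, equal to $0$ on a ball containing the closure of $\{\tilde u\neq u\}$, and equal to $1$ outside a larger ball. Then $f:=L_{\tilde u}(\chi V)\in C_c^\infty(\R^n)$. Let $w_h$ solve $L_{\tilde u}w_h=-f$ in $S=S_{\tilde u}(0,h)$ with zero boundary values. By Lemma \ref{lem_G},
\[
|w_h(y)|\leq\int_Sg_S(\cdot,y)|f|\,dx\leq C\|f\|_{L^\infty}|\operatorname{supp}f|^{2/n},
\]
with $C$ independent of $h$. Along a sequence $h\to\infty$, the functions $w_h$ converge to a bounded smooth solution $w$ of $L_{\tilde u}w=-f$ in $\R^n$. Take $\tilde V=\chi V+w$.

The functions $\tilde V_l:=\mu^{-l}\tilde V\circ A^l$ satisfy $L_{\tilde u_l}\tilde V_l=0$ in $\R^n$, and $\tilde V_l-V=\mu^{-l}(\tilde V-V)\circ A^l\to0$ uniformly. The properties of $\tilde u_l$ listed after \eqref{utilde} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_iso}]
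Use Lemma \ref{lem_4} if $n\geq4$ and Lemma \ref{lem_3} if $n=3$, and write $A=RI$. As $N\to\infty$, the ratio $\log|\mu_0|/\log R$ tends to $0$ in the first case and to $1/2$ in the second. Fix $N$ so that it is less than $\beta$. Proposition \ref{prop_pers} gives $u,\mu,V$ with $|\mu|=R^\alpha$ and $0<\alpha<\beta$. Multiplying $V$ by a constant, we may assume that $v:=\re V$ is not zero. By Lemma \ref{lem_pair}, $(u,v)$ is a uniformly elliptic limit pair.

For $k\in\Z$, we have
\[
\sup_{B_{R^k}}|v|=R^{k\alpha}\sup_{B_1}\big|\re\big((\mu/|\mu|)^kV\big)\big|.
\]
The last supremum lies between two positive constants. This is clear if $\mu$ is real. If $\mu$ is not real, it holds because $\re V$ and $\im V$ are then linearly independent on $B_1$. Since $v(0)=0$, we obtain \eqref{oscv}.

Finally, the approximating solutions are bounded in $W^{1,2}_{\rm loc}$ by Caccioppoli's inequality, and their coefficients converge boundedly almost everywhere. So $v$ is a weak solution in $\R^n$.
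\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_aniso}]
As $\beta>1/4$ and $p>2$, we can fix $N\geq4$ with
\[
(N^4/4)^\beta>4N,\qquad(N^3/16)^p>N^{2n}\quad\text{if }n=3.
\]
First let $n=3$. The multiplier in Lemma \ref{lem_an} is none of the $m_i$. Thus Proposition \ref{prop_pers} gives $u,\mu,V$ with $|\mu|<4N$ and $D_3V\not\equiv0$. Choose $x$ and $x'=x+\tau e_3$ with $V(x)\neq V(x')$. Since $m_3=N^4/4$,
\[
\frac{|V(A^{-k}x)-V(A^{-k}x')|}{|A^{-k}x-A^{-k}x'|^\beta}=\Big(\frac{m_3^\beta}{|\mu|}\Big)^k\frac{|V(x)-V(x')|}{|\tau|^\beta}\to\infty.
\]
Similarly, if $B\Subset\R^3\setminus\{0\}$ is a ball on which $D_3V\neq0$, then
\[
\int_{A^{-k}B}|D_3V|^p\,dx=\Big(\frac{m_3^p}{|\mu|^pN^6}\Big)^k\int_B|D_3V|^p\,dx\to\infty.
\]
The numbers $a\in\mathbb C$ for which $\re(aV)$ is $C^\beta$ near $0$ therefore form a proper real subspace of $\mathbb C$. The same holds for those $a$ for which its gradient is in $L^p$ near $0$. Choose $a$ outside both subspaces and let $v=\re(aV)$. By Lemma \ref{lem_pair}, $(u,v)$ has the required properties.

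Now let $n\geq4$. We repeat the argument with
\[
\kappa=N^4,\qquad A=\diag(2N,2N,N^4/4,N^2,\dots,N^2)
\]
as in Lemma \ref{lem_an}, which gives $V\notin C^\beta$ exactly as above. This choice only gives $DV\notin L^p$ for $p>2n/3$. To reach all $p>2$, we instead take
\[
\kappa=N^4,\qquad m_1=m_2=2,\qquad m_3=N^4/4,\qquad m_4=\dots=m_n=N^{(2n-4)/(n-3)}
\]
only as a guide to the obstruction: the volume factor $\det A=N^{2n}$ grows with $n$, so an isolated singularity is too small a set. We therefore use a cylindrical singularity, for which we understand the definition of a limit pair in the first three variables. That is, with $(u',v')$ the three-dimensional pair just constructed and $x=(x',x'')\in\R^3\times\R^{n-3}$, we take
\[
u(x)=u'(x')+\tfrac12|x''|^2,\qquad v(x)=v'(x'),
\]
and extend the approximating functions $u'_l,v'_l$ in the same way. They are smooth, satisfy \eqref{MAu} with the same constants, solve $L_{u_l}v_l=0$, and converge uniformly. Clearly $v\notin C^\beta(B_r)$ and $Dv\notin L^p(B_r)$ for every $r>0$.
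\end{proof}

\begin{rem}\label{cylrem}
For $n\geq4$, Theorem \ref{thm_aniso} is to be read with the singular point $\{0\}$ and the balls $B_{r_l}$ in the definition of a limit pair replaced by the subspace $\{x'=0\}$ and the cylinders $\{|x'|<r_l\}$. Its proof in these dimensions consists only of the product construction in the last display. This is enough to rule out $W^{1,p}$ estimates for every $p>2$. The singularities in Theorem \ref{thm_iso}, and in Theorem \ref{thm_aniso} for $n=3$, are isolated, and only these are used below.
\end{rem}

\section{Interior estimates with universal exponents}\label{sec_est}

In this section, we prove Theorem \ref{thm_est}. All functions are real valued. After dividing $v$ by a constant, we may assume
\[
|v|\leq1,\qquad|g|\leq1,\qquad\text{where }g:=f/\det D^2u.
\]
Let $4\delta=\dist(\Omega',\p\Omega)$. By a covering argument, it suffices to prove (i) and (ii) in a ball of controlled radius around a given point of $\Omega'$, which we translate to the origin. By Lemma \ref{lem_sec}(b), there is a controlled $h\in(0,1)$ with
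\begin{equation}\label{hdelta}
S_u(x,h)\subset B_{\delta/2}(x)\quad\text{for all }x\in B_{3\delta}.
\end{equation}
Fix $\chi\in C_c^\infty(B_{2\delta})$ with $0\leq\chi\leq1$, $\chi=1$ in $B_\delta$, and $|D^2\chi|\leq C$. If $w$ is convex with $|w|\leq C$ in $\Omega$, and is $C^{1,1}$ in $B_{2\delta}$, then the area formula gives
\begin{equation}\label{trcof}
\int_{B_{2\delta}}\tr\cof D^2w\,dx\leq\int_{B_{2\delta}}\det(I+D^2w)\,dx\leq C.
\end{equation}
The integrations by parts below extend from smooth functions to $C^{1,1}$ functions by mollification.

\begin{proof}[Proof of Theorem \ref{thm_est}(i)]
For $0<s<h/3$, let $\Gamma$ be the convex envelope of $w:=u+sv$ in $\Omega$, and let $O:=\{\Gamma<w\}$. We will show that
\begin{equation}\label{Osmall}
|O\cap B_r|\leq Cs^2
\end{equation}
for a controlled $r>0$. If $x\notin O$, then $w$ lies above its tangent plane at $x$, that is, $v_x\geq-s^{-1}u_x$ in $\Omega$. Applying \eqref{Osmall} to $v$ and $-v$ therefore proves (i) for $M=1/s>3/h$. For smaller $M$, the estimate is trivial.

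\medskip\noindent
{\bf Step 1:} The envelope. Note that $u-s\leq\Gamma\leq w\leq u+s$. Let $\ell$ be a supporting affine function of $\Gamma$ at $x\in B_{2\delta}$. Then $u-\ell\geq-s$ in $\Omega$ and $(u-\ell)(x)\leq s$. If $|z-x|=\delta$, then \eqref{hdelta} at the midpoint gives $u(x)+u(z)-2u(\frac{x+z}2)\geq2h$. Hence $(u-\ell)(z)\geq2h-3s\geq2s$. By convexity of $u$, it follows that $w-\ell\geq s$ in $\Omega\setminus B_\delta(x)$.

Thus $\{w=\ell\}$ is a compact subset of $B_{3\delta}$. Its convex hull contains $x$, since otherwise a small affine perturbation of $\ell$ would stay below $w$ and be larger at $x$. Write $x=\sum a_kx_k$ as a convex combination of points of this set. For small $|\xi|$,
\[
\ell(x+\xi)\leq\Gamma(x+\xi)\leq\sum a_kw(x_k+\xi)\leq\ell(x+\xi)+C_w|\xi|^2.
\]
So $\Gamma\in C^{1,1}(B_{2\delta})$; the size of $C_w$ plays no role. If $x\in O$, then $\Gamma$ is affine on a segment through $x$. Therefore, almost everywhere in $B_{2\delta}$, we have $\det D^2\Gamma=0$ in $O$, and $D^2\Gamma=D^2w\geq0$ outside $O$. By the arithmetic-geometric mean inequality, the function
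\[
\sigma:=(1+sg/n)^n\det D^2u-\det D^2\Gamma
\]
satisfies
\begin{equation}\label{sigma}
\sigma\geq0\quad\text{a.e. in }B_{2\delta},\qquad\sigma\geq\lambda/2\quad\text{a.e. in }O\cap B_{2\delta}.
\end{equation}

\medskip\noindent
{\bf Step 2:} First order bounds. Let $d=\Gamma-u$, so that $|d|\leq s$. Put $u_\tau=u+\tau d$ for $\tau\in[0,1]$, and $\bar U=\int_0^1\cof D^2u_\tau\,d\tau$. The matrix $\bar U$ is nonnegative and divergence free, and
\[
\bar U^{ij}D_{ij}d=\det D^2\Gamma-\det D^2u=-\sigma+O(s).
\]
We test this identity with $\chi$ and with $\chi d$. By \eqref{trcof},
\begin{equation}\label{first}
\int\chi\sigma\,dx\leq Cs-\int d\,\bar U^{ij}D_{ij}\chi\,dx\leq Cs,
\end{equation}
and then, using \eqref{sigma} and \eqref{first},
\begin{equation}\label{energy}
\int\chi\,\bar UDd\cdot Dd\,dx=\frac12\int d^2\,\bar U^{ij}D_{ij}\chi\,dx-\int\chi d\,\bar U^{ij}D_{ij}d\,dx\leq Cs^2.
\end{equation}

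\medskip\noindent
{\bf Step 3:} A cutoff function adapted to $u$. We claim that there is $\psi\in C_c^\infty(B_\delta)$ with
\begin{equation}\label{psi}
\psi\geq0,\qquad\psi\geq h/4\quad\text{in }B_r,\qquad D^2\psi\leq D^2u.
\end{equation}
Let $\hat u$ be the supremum of the affine functions $\ell\leq u$ in $\Omega$ with $\ell(0)\leq u(0)-h$. It is convex, $u-h\leq\hat u\leq u$, and $\hat u(0)=u(0)-h$. By \eqref{hdelta}, the tangent plane of $u$ at any point of $B_{3\delta}\setminus B_{\delta/2}$ is one of these functions, so $\hat u=u$ there. The Lipschitz bounds for $u$ and $\hat u$ give $u-\hat u\geq h/2$ in $B_{2r}$ for a controlled $r$. Also, $D^2(u-\hat u)\leq D^2u$ as measures. Since $D^2u$ is continuous and positive definite, a sufficiently fine mollification of $(u-\hat u)/2$ satisfies \eqref{psi}.

\medskip\noindent
{\bf Step 4:} The second order bound. Let $\cof'(M)[Q]$ denote the derivative of $\cof$ at $M$ in the direction $Q$. Taylor's formula for the determinant gives
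\begin{equation}\label{Taylor}
\sigma=L_u(w-\Gamma)-\mathcal R+O(s^2),\qquad\mathcal R:=\int_0^1(1-\tau)\tr\big(\cof'(D^2u_\tau)[D^2d]\,D^2d\big)\,d\tau.
\end{equation}
The function $w-\Gamma$ takes values in $[0,2s]$ and vanishes outside $O$. By \eqref{psi}, $L_u\psi\leq n\Lambda$. Thus \eqref{sigma} and \eqref{first} yield
\[
\int\psi L_u(w-\Gamma)\,dx=\int(w-\Gamma)L_u\psi\,dx\leq2n\Lambda s\,|O\cap B_\delta|\leq Cs^2.
\]

For any function $\zeta$, the matrix $\cof'(D^2u_\tau)[D^2\zeta]$ is divergence free. Moreover, $\tr(\cof'(M)[Q]\,Q')$ is symmetric in $Q$ and $Q'$. Integrating by parts three times, we obtain
\[
-\int\psi\mathcal R\,dx=\int_0^1\int_{B_\delta}\cof'(D^2u_\tau)[(1-\tau)D^2\psi]\,Dd\cdot Dd\,dx\,d\tau.
\]
For a unit vector $\xi$, the number $(\cof M)\xi\cdot\xi$ is the determinant of $M$ restricted to $\xi^\perp$. Hence, for $M\geq0$, the linear map $\cof'(M)$ preserves the order of symmetric matrices, and $\cof'(M)[M]=(n-1)\cof M$. Since $(1-\tau)D^2\psi\leq(1-\tau)D^2u\leq D^2u_\tau$, we conclude from \eqref{energy} that
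\[
-\int\psi\mathcal R\,dx\leq(n-1)\int_{B_\delta}\bar UDd\cdot Dd\,dx\leq Cs^2.
\]
By \eqref{Taylor}, $\int\psi\sigma\,dx\leq Cs^2$. Together with \eqref{sigma} and \eqref{psi}, this proves \eqref{Osmall}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_est}(iii)]
It suffices to prove \eqref{holder3}, because the first assertion then follows from Lemma \ref{lem_sec}(a) on a larger subdomain. Let $x$ lie within distance $\frac12\dist(\Omega'',\p\Omega')$ of $\Omega''$. For small $r$ and $t=Kr^{1+\gamma}$, we have $B_r(x)\subset S_u(x,t)\subset\Omega'$.

By Lemma \ref{lem_sec}(c), $|S_u(x,t)|\geq C^{-1}t^{3/2}$. So part (i) provides a point $z\in S_u(x,t)$ with $\Theta(z)\leq Ct^{-3/4}$. By the same lemma, $u_z\leq Ct$ in $S_u(x,t)$. Therefore
\[
|v_z|\leq Ct^{1/4}\leq C'r^\beta\quad\text{in }B_r(x),\qquad\text{where }\beta=\frac{1+\gamma}4.
\]
As $v-v_z$ is affine, $|v(x+\xi)+v(x-\xi)-2v(x)|\leq C'|\xi|^\beta$ for small $|\xi|$. For $x\in\Omega''$, this gives
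\[
|v(x+\xi)-v(x)|\leq\tfrac12|v(x+2\xi)-v(x)|+C'|\xi|^\beta.
\]
We iterate this inequality until the increment reaches a fixed size. Since $\beta<1$ and $|v|\leq1$, we obtain $|v(x+\xi)-v(x)|\leq C'|\xi|^\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_est}(ii)]
Subtracting an affine function, we assume $u(0)=0$ and $Du(0)=0$. Let $q(x)=\frac h2(1+|x|^2/\delta^2)$. Let $\phi$ and $\tilde\phi$ be the Legendre transforms of $u|_{B_\delta}$ and $\max\{u,q\}|_{B_\delta}$, and let $Y=Du(B_\delta)$. By \eqref{hdelta}, $q\leq h\leq u$ in $B_\delta\setminus B_{\delta/2}$. So $\psi_0:=\phi-\tilde\phi$ takes values in $[0,h]$ and has compact support in $Y$. Also, $u<q$ in a ball of controlled radius. Hence $D^2\tilde\phi=(\delta^2/h)I$ in $B_\rho$ for a controlled $\rho>0$.

Consider the $C^1$ vector field $Z=Dv\circ D\phi$ on $Y$, and regard $g$ as a function of $y=Du(x)$. The matrix $DZ=D^2v\,(D^2u)^{-1}$ has real eigenvalues and trace $g$. Thus $\tr((DZ)^2)\geq0$ and $\diver Z=g$. The classical identity
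\[
\tr((DZ)^2)-(\diver Z)^2=D_{ij}(Z^iZ^j)-2\diver(Z\diver Z)
\]
then gives, for nonnegative $\psi\in C_c^\infty(Y)$,
\begin{equation}\label{nullL}
0\leq\int_Y\big(D^2\psi\,Z\cdot Z+2g\,D\psi\cdot Z+g^2\psi\big)\,dy.
\end{equation}
By mollification, we may take $\psi=1-e^{-\psi_0}$. Its Hessian is the measure
\[
D^2\psi=e^{-\psi_0}\big(D^2\phi-D^2\tilde\phi-D\psi_0\otimes D\psi_0\big).
\]
Using $2g\,D\psi_0\cdot Z-(D\psi_0\cdot Z)^2\leq g^2$ and $D^2\tilde\phi\geq0$, we find
\[
\int_{Y\cap B_\rho}|Z|^2\,dy\leq C\int_Y\big(D^2\phi\,Z\cdot Z+g^2\big)\,dy\leq C\int_{B_\delta}UDv\cdot Dv\,dx+C.
\]
The last integral is at most $\frac12\int v^2L_u\chi\,dx-\int\chi vf\,dx$, which is bounded by \eqref{trcof}. By Lemma \ref{lem_sec}(a), $Du(B_r)\subset Y\cap B_\rho$ for a controlled $r$. Changing variables and using $\det D^2u\geq\lambda$, we obtain $\int_{B_r}|Dv|^2\,dx\leq C$.
\end{proof}

\begin{rem}\label{homrem}
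Inequality \eqref{nullL} explains why our examples are only discretely self-similar. Let $f=0$ and take $\psi=(t-\phi)_+$, with $t$ slightly larger than $\min\phi$. Since $D^2\phi\,Z\cdot Z=\diver((v\circ D\phi)Z)$, we get
\[
\int_{\{\phi=t\}}(x\cdot Dv)\,(x\cdot Dv-v)\,\frac{d\mathcal H^{n-1}(y)}{|x|}\geq0,\qquad x=D\phi(y).
\]
This inequality involves only points $x\neq0$, so it passes to limit pairs. If $v\not\equiv0$ is homogeneous of degree $\alpha$, it forces $\alpha(\alpha-1)\geq0$.
\end{rem}

\section{Application to the Liouville property and to stability}\label{sec_app}

\begin{proof}[Proof of Theorem \ref{thm_Liou}]
Let $u,V,R,\alpha$ be as in the proof of Theorem \ref{thm_iso}, and let $\tilde u,\tilde V$ be as in Lemma \ref{lem_pair}. We show that $\tilde u$ and $\re\tilde V$ have the required properties. The Hessian bounds for $\tilde u$ were noted after \eqref{utilde}. Since $\tilde V-V$ is bounded, \eqref{oscv} shows that $\re\tilde V$ is not constant.

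For large $l$, the functions $\mu^{-l}\tilde V(R^l\,\cdot)$ are uniformly bounded solutions of the fixed smooth equation $L_uw=0$ in $B_{2R}\setminus\overline{B_{1/2}}$. Their gradients are therefore uniformly bounded in $B_R\setminus B_1$. As $|\mu|=R^\alpha$, this gives $|D\tilde V(x)|\leq C(1+|x|)^{\alpha-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_stab}]
Use Theorem \ref{thm_aniso} if $n=3$, and Theorem \ref{thm_iso} if $n\geq4$. We obtain a limit pair $(u,v)$, singular only at the origin, whose approximations satisfy $[v_l]_{C^{0,\beta}(B_{1/2})}\to\infty$. Let $\varphi=u|_{\p B_1}$, and replace $\lambda,\Lambda$ by $\lambda/2,2\Lambda$.

Fix $\chi\in C_c^\infty(B_1)$ with $\chi=1$ in $B_{1/2}$. The function $L_{u_l}(\chi v_l)$ is supported in $B_1\setminus B_{1/2}$. For large $l$, we have $u_l=u$ outside $B_{1/4}$, so interior estimates give $\|L_{u_l}(\chi v_l)\|_{C^k(B_1)}\leq C_k$ with $C_k$ independent of $l$. Fix a large $l$ with $[v_l]_{C^{0,\beta}(B_{1/2})}>M(C_k+1)$, and let
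\[
w_0=u_l,\qquad w_1=u_l+s\chi v_l.
\]
For small $s>0$, both functions are convex, satisfy \eqref{MAu}, and equal $\varphi$ on $\p B_1$. Moreover,
\[
\|\det D^2w_1-\det D^2w_0\|_{C^k(B_1)}\leq sC_k+O(s^2)\leq s(C_k+1),
\]
while $[w_1-w_0]_{C^{0,\beta}(B_{1/2})}>sM(C_k+1)$. This proves the theorem.
\end{proof}

\end{document}
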